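# There Is No Largest Non-Generator among the Context-Free Languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** A context-free language is a *generator* if every context-free language is its image under a rational transduction. In 1970 Greibach showed that the non-generators form a full AFL, and asked whether this family is principal, i.e. whether a single non-generator yields all the others. We prove that it is not. More generally, no recursively enumerable set of grammars for non-generators generates the family.

The proof resembles the method by which Luttenberger and Schlund extend Parikh's theorem: unfold a grammar up to a threshold, and show that the derivation trees beyond the threshold contain pump trees that can be handled independently of each other.

## 1 Introduction

**Motivation.** A language $L$ *dominates* $L'$ if $L'=\tau(L)$ for some rational transduction $\tau$. For instance, the palindromes dominate $\{a^nb^n\mid n\ge0\}$, and the Dyck language over two pairs of brackets dominates every context-free language. Context-free languages with the latter property are called *generators*. All other context-free languages form the family $\mathrm{Nge}$.

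Greibach [Gre70] proved that $\mathrm{Nge}$ is a full AFL closed under substitution, and asked whether one of its members dominates all the others. A negative answer has long been conjectured, and the question is recorded as open in [ABBN79, Ber79, ABB97].

To see the difficulty, consider the nonexpansive languages, which have grammars whose derivation trees are of bounded dimension (Horton–Strahler number). They are the union of a strictly increasing, explicitly given hierarchy of families, each closed under transductions. So none of them dominates all the others. For $\mathrm{Nge}$ no such hierarchy is known, since the family is defined only by what its members cannot do.

**Contribution and related work.** We prove Greibach's conjecture in a stronger form: for every recursively enumerable set of grammars for non-generators, some non-generator is dominated by none of their languages (Theorem 6.1). In particular, no effective hierarchy exhausts $\mathrm{Nge}$.

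We attach to every counter program $P$ a language $L_P=H\cup Z$. Here $H$ is a bracket language whose leaves carry attempted computations of $P$. The language $Z$ consists of words, correctly bracketed or not, in which errors recur at places carrying the same numerical label. If $P$ does not halt, then repeating any attempt leads into $Z$. This hides the bracket structure, and $L_P$ is a non-generator (Theorem 3.5).

The main work is a decidable test on a grammar $G$ and a program $P$. The test succeeds if $L(G)=L_P$. If it succeeds and $P$ halts, then $L(G)$ is a generator. An enumeration of the non-generators would therefore give an enumeration of the non-halting programs.

The test resembles the method of Luttenberger and Schlund [LS11], who continue the study of tree dimension in [EKL07]. They unfold a grammar so that it generates the derivation trees up to a given dimension. In a tree beyond this bound they find many independent pump trees, which they move in order to obtain many trees with the same Parikh vector. We unfold with respect to other bottom-up parameters, and we remove or repeat the pump trees found beyond the threshold in order to destroy numerical coincidences.

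Three ideas are borrowed:

- Adding all malformed words to a language is a device of Goldstine [Gol72].
- The proof of Lemma 4.1 adapts Knuth's analysis of parenthesis languages [Knu67].
- The final argument by enumeration follows the pattern of Hartmanis's succinctness theorems [Har80].

The closest earlier results concern subfamilies of $\mathrm{Nge}$. The substitution closure of the linear and the one-counter languages is not principal [Gre70, Ber79], and Boasson [Boa73] showed that it is strictly smaller than $\mathrm{Nge}$. Criteria separating generators from non-generators were obtained from iterative pairs [Bea79] and from the rational index [BCN81]. We know of no earlier answer to Greibach's question.

**Structure of the paper.** Section 2 collects the results we use, and Section 3 defines the languages $L_P$. Section 4 gives two unfoldings of a grammar. Section 5 obtains the test by pumping, and Section 6 proves the main theorem. The lemmas are proved in the appendix.

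## 2 Preliminaries

**Context-free grammars.** Whenever we consider derivation trees, the grammar is in Chomsky normal form, possibly with several start variables. The *gaps* of a word are the positions before, between and after its letters. The *ends* of a node are the two gaps delimiting its yield. The yields of two nodes never cross: they are nested or disjoint.

If $v$ is a proper descendant of $u$, the *context* from $u$ to $v$ is the subtree at $u$ with the subtree at $v$ cut off. It is a *pump tree* if $u$ and $v$ carry the same variable. A pump tree may be removed or repeated.

An *unfolding* of a grammar $G$ is a grammar whose variables are annotated variables of $G$, such that erasing the annotations turns its derivation trees into derivation trees of $G$. We say that it *selects* the trees so obtained. We use two classical facts.

**(F1)** [TW68, Don70] Every monadic second-order (MSO) sentence about finite labelled trees of bounded degree can effectively be translated into a tree automaton. Hence every MSO-definable set of derivation trees is selected by a computable unfolding. Likewise, the depth-first tours of an MSO-definable set of trees form a context-free language, effectively.

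**(F2)** [Par66] Parikh images of context-free languages are effectively semilinear. Hence, for letters $x_1,\dots,x_k$, it is decidable whether a context-free language contains a word $x_1^{i_1}\cdots x_k^{i_k}$ whose exponents satisfy a given system of linear equations and inequalities.

**Cones.** A *cone* is a family of languages closed under rational transductions. It is *principal* if it consists of the languages dominated by one language. A *full AFL* is a cone that is also closed under union, product and star. All these operations, as well as substitution, are effective on context-free grammars.

A grammar is *nonexpansive* if no variable derives a sentential form containing that variable twice. A language is nonexpansive if it has such a grammar.

**(F3)** [Ynt67, GS68, Ber79] The nonexpansive languages include the linear ones and form a full AFL closed under substitution. None of them is a generator.

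**(F4)** [Ber79] The language $E$ given by $S\to\langle S;S\rangle$ and $S\to d$ is a generator.

If $uv^kw\in E$ for all large $k$, then $v$ is empty. Indeed, $v$ must contain as many opening as closing brackets, so the nesting depth stays in a bounded interval along $v^k$. But a factor of a word of $E$ along which the depth varies by at most $h$ has length $O(2^h)$. In particular, every regular subset of $E$ is finite.

## 3 Programs and Collisions

We write counter values in unary with the letter $a$. Runs of the letter $b$ serve as labels and play no role in the computation.

**Definition 3.1.** Let $\Gamma$ be a finite set of *instructions*. Each $\gamma\in\Gamma$ has two positive integers $p_\gamma,q_\gamma$ and a *colour* in $\mathbb Z/3\mathbb Z$.

A *cell* is a word of $b^+a^+b^+$, and its two runs of $b$'s are called *tags*. A *round* is a word $z_0\gamma_1z_1\cdots\gamma_kz_k$ with cells $z_i$, in which the colour increases by one from each instruction to the next.

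A *step* is an occurrence of an instruction. Together with the two adjacent cells it forms its *window*
$$b^i\cdot a^mb^{i'}\gamma\, b^{j'}a^{m'}\cdot b^j .$$
The middle factor is the *core* of the step. The tags $b^i$ and $b^j$ are its *left* and *right* tag, the other two are its *inner* tags, and $i+j$ is its *weight*. The step is *exact* if $q_\gamma m'=p_\gamma m$, and *faulty* otherwise.

A *program* $P$ consists of $\Gamma$ and a regular set $R$ of rounds that is closed under changing the lengths of tags. It *halts* if $R$ contains a round all of whose steps are exact. ◇

Consecutive steps of a round are *neighbours*. Two steps have disjoint windows unless they are neighbours, and steps with the same instruction are never neighbours. A tag is the left or right tag of at most one step. An inner tag of $s$ can play this role only for a neighbour of $s$.

**Lemma 3.2.** The set of programs that do not halt is not recursively enumerable.

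**Definition 3.3.** For a program $P$, the *format* is the regular language
$$F=(\ell^*\,\#R\,c^+\,\bar r^*\,\bar\ell\, r)^*\ \ell^*\,\#R\,c^+\,\bar r^* .$$
The language $H\subseteq F$ is generated by
$$S\to \ell S\bar\ell\, rS\bar r,\qquad S\to\#\rho\, c^{|\rho|+1}\quad(\rho\in R).$$

A *collision* in a word of $F$ is a pair of distinct faulty steps with the same instruction and the same weight. Let $Z$ consist of the words of $F$ that have steps $s_1,\dots,s_{10}$, in this order and in ten different rounds, such that $(s_1,s_2),\dots,(s_9,s_{10})$ are collisions. Set $L_P=H\cup Z$. ◇

We ask for five collisions so that the removal of one pump tree cannot lead from a collision-free word into $Z$.

**Lemma 3.4.**

1. $H$ is context-free and $Z$ is nonexpansive. For every $k$, the words of $H$ with at most $k$ rounds form a nonexpansive language.
2. If $z\in F$ has no collision, and $z'\in F$ arises from $z$ by deleting at most two factors, then $z'\notin Z$.

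**Theorem 3.5.** If $P$ does not halt, then $L_P\in\mathrm{Nge}$.

*Proof.* Suppose $\tau(L_P)=E$. Realize $\tau$ by a finite transducer with $k$ states that reads at most one letter per transition and accepts only inputs from $F$. Call a state *heavy* if it lies on a cycle whose input contains $\#$.

Consider any accepting path through a heavy state, and insert such a cycle $j$ times. For large $j$ the input contains ten copies of one round. Since $P$ does not halt, this round has a faulty step, so the input is in $Z$. The output is thus in $E$ for all large $j$. It follows that the cycle has empty output, and that the output of the original path is in $E$.

The outputs of accepting paths through heavy states therefore form a regular subset of $E$, which is finite. Every other accepting path reads at most $k$ rounds. So $E$ is the union of a finite set and the image under $\tau$ of the words of $L_P$ with at most $k$ rounds. By Lemma 3.4 and (F3), $E$ is nonexpansive, contradicting (F4). ∎

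## 4 Unfolding

Fix a program $P$. Our first unfolding separates the derivation trees that follow the brackets of $H$ closely from those that do not. It confines the difference between an arbitrary context-free language and $H$ to a context-free set.

**Lemma 4.1.** From $P$ and a grammar $G$ one can compute a grammar $K$ with $L(K)\subseteq F$ such that:

1. a word of $F\setminus L(K)$ is in $L(G)$ if and only if it is in $H$;
2. if $L(G)=L_P$, then every word of $L(K)$ has a collision.

It remains to analyse how a grammar can force a collision. For the rest of this section and the next, let $K$ be a grammar with $n$ variables and $L(K)\subseteq F$, and set $N=n2^n$. A *mark* is a letter other than $b$. A gap *lies in* a tag if it is inside the tag or at one of its borders.

**Definition 4.2.** In a derivation tree of $K$, let $s,s'$ be two steps with the same instruction $\gamma$, with $s$ to the left of $s'$. Let $T_1,T_2$ be the left and right tag of $s$, and $T_3,T_4$ those of $s'$. Nodes $u,v$ *link* $(s,s')$ if the ends of $u$ lie in $T_1$ and $T_4$, and the ends of $v$ lie in $T_2$ and $T_3$.

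A *patch* for $(X,Y,\gamma)$ is a context deriving
$$X\Rightarrow^+ b^i\,w\,b^j\;Y\;b^k\,w'\,b^l\qquad(i,j,k,l\ge0),$$
where $w,w'$ are cores of exact steps with instruction $\gamma$. Each of the four inner tags must be longer than $3N\mu$, where $\mu$ is the number of marks in $ww'$.

A derivation tree is *patchable* if a patch for $(X,Y,\gamma)$ exists whenever nodes labelled $X$ and $Y$ link a pair with instruction $\gamma$. ◇

**Lemma 4.3.**

1. One can compute an unfolding $K^\flat$ of $K$ that selects exactly the patchable trees.
2. If $(s,s')$ is linked, then no other linked pair contains $s$, $s'$, or a neighbour of one of them.

**Example 4.4.** A grammar can enforce equal weights for two steps by emitting the letters of $T_1T_2$ and $T_3T_4$ in pairs, from the outside in. For long tags this links the two steps.

If the grammar also checks that the cores are faulty, as the natural grammar for $Z$ does, then there is no patch. If it omits this check, a patch makes both steps exact, and their equal weights become harmless. ◇

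## 5 Pumping

We now show that linking is the only way to force equal weights on long tags.

A *socket* of a derivation tree is a node, labelled $X$, together with a pump tree deriving $X\Rightarrow^+b^iXb^j$. Inserting the pump tree adds $i$ and $j$ letters at the two ends of the node. Since $L(K)\subseteq F$, these letters land in existing tags. The socket *feeds* the tags that it lengthens.

A long tag need not be fed, because the grammar may tie its length to the number of marks elsewhere. Repeating a pump tree that contains marks creates new tags, which must be treated in turn. The next lemma shows that this process terminates. Set $\Lambda(K)=(6n+3)N$.

**Lemma 5.1.**

1. Each inner tag of a patch is fed by a socket within the patch.
2. Suppose $L(K)$ contains a word all of whose tags have length at least $\Lambda(K)$. Then there is a $D$ such that, for every $\Theta$, some derivation tree of $K$ has only two kinds of tags:
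   - *short* tags, which have length at most $D$ and are fed;
   - *long* tags, which have length greater than $\Theta$. Of any two long tags, one is more than three times as long as the other.

Call $K$ *loose* if $L(K^\flat)$ contains a word all of whose tags have length at least $\Lambda(K^\flat)$. This is decidable, by intersecting with a regular language.

**Theorem 5.2.**

1. If $K$ is loose, then $L(K)$ contains a word without collisions.
2. If $K$ is not loose and $P$ halts, then there is a round $\rho\in R$ such that $L(K)$ contains no word all of whose rounds equal $\rho$.

*Proof.* For the second claim, take a round of $R$ with only exact steps, say with $\mu$ marks. Obtain $\rho$ by making all its tags longer than both $\Lambda(K^\flat)$ and $6N\mu$. Suppose a word of $L(K)$ has only the round $\rho$. In any derivation tree of this word, the context between two linking nodes is itself a patch. So the word is in $L(K^\flat)$, and $K$ is loose.

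For the first claim, fix one patch for every triple that has one. Apply Lemma 5.1(2) to $K^\flat$. Let $D'$ bound both $D$ and the lengths of the tags in the fixed patches, and take $\Theta=3D'$. Erasing the annotations gives a patchable tree of $K$. Sockets remain sockets. We modify this tree in two stages.

*Patching.* Take a linked pair $(s,s')$ with linking nodes $u,v$, and replace the context from $u$ to $v$ by the fixed patch. The result is a derivation tree of $K$, so its yield is in $F$. The steps $s,s'$ are now exact, and they are still linked.

Every node that was removed or inserted has both ends in the windows of $s$ and $s'$. Every other node keeps its label, and if one of its ends lay in a tag, it still lies in that tag. This has three consequences.

- Tags outside the two windows keep their lengths and the sockets feeding them.
- The four inner tags have length at most $D'$ and are fed, by Lemma 5.1(1).
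- The set of linked pairs is unchanged. A pair linked by a removed or inserted node contains $s$, $s'$ or one of their neighbours. By Lemma 4.3(2), applied before and after the replacement, that pair is $(s,s')$.

We treat all linked pairs in this way, one after the other. By Lemma 4.3(2) their windows are disjoint, so no replacement disturbs an earlier one.

Afterwards, every step in a linked pair is exact. The left and the right tag of every other step are each either long, or fed and of length at most $D'$.

*Feeding.* Choose a feeding socket for each of these fed tags. We insert each chosen socket some number of times. This changes only the lengths of tags, so exact steps stay exact.

Let $s,s'$ be two steps with the same instruction, neither of which is in a linked pair, and name their tags as in Definition 4.2. The difference of their weights,
$$\Delta=|T_1|+|T_2|-|T_3|-|T_4|,$$
is an affine function of the numbers of insertions. We claim that it is not identically zero.

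Suppose it is. If one of the four tags is long, then before any insertion the longest of them is more than three times as long as each of the others, so $\Delta\ne0$. Hence all four are fed by chosen sockets.

None of these sockets changes $\Delta$, so each has one end in $T_1$ or $T_2$ and the other in $T_3$ or $T_4$. A node with ends in $T_1,T_3$ would cross a node with ends in $T_2,T_4$, so these two kinds do not both occur. As all four tags are fed, there must be a node with ends in $T_1,T_4$ and a node with ends in $T_2,T_3$. Then $(s,s')$ is linked, a contradiction.

Finitely many nonzero affine functions are simultaneously nonzero at some tuple of natural numbers. We use such a tuple for the insertions. In the resulting word, any two faulty steps with the same instruction have different weights. ∎

## 6 Non-Principality

**Theorem 6.1.** Let $\mathcal G$ be a recursively enumerable set of context-free grammars whose languages are non-generators. Then some non-generator is not dominated by $L(G)$ for any $G\in\mathcal G$.

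*Proof.* Rational transductions can be enumerated, are effective on grammars, and map non-generators to non-generators. So we may assume that every language dominated by some $L(G)$, $G\in\mathcal G$, itself has a grammar in $\mathcal G$.

Write $K(G,P)$ for the grammar of Lemma 4.1, and let
$$W=\{P\mid K(G,P)\text{ is not loose for some }G\in\mathcal G\}.$$
This set is recursively enumerable.

No program in $W$ halts. Otherwise, take $P\in W$ that halts, a corresponding $G$, and the round $\rho$ of Theorem 5.2(2). Let $F_\rho$ be the regular set of words in $F$ all of whose rounds equal $\rho$. By Lemma 4.1(1),
$$L(G)\cap F_\rho=H\cap F_\rho=h(E),$$
where $h$ maps the letters $\langle$, $;$, $\rangle$, $d$ to $\ell$, $\bar\ell r$, $\bar r$, $\#\rho c^{|\rho|+1}$, respectively. The morphism $h$ is injective, so $E=h^{-1}(L(G)\cap F_\rho)$. Then $L(G)$ is a generator, contrary to the assumption.

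By Lemma 3.2 there is a non-halting program $P\notin W$. By Theorem 3.5, $L_P$ is a non-generator. Suppose $L_P=L(G)$ for some $G\in\mathcal G$. By Lemma 4.1(2), every word generated by $K(G,P)$ has a collision. By Theorem 5.2(1) this grammar is not loose, so $P\in W$, a contradiction. ∎

Taking a single grammar answers Greibach's question.

**Corollary 6.2.** The cone $\mathrm{Nge}$ is not principal.

Since $\mathrm{Nge}$ is a full AFL closed under substitution [Gre70], closing $\mathcal G$ under these operations gives another recursively enumerable set of grammars for non-generators. We obtain:

**Corollary 6.3.** $\mathrm{Nge}$ is not a principal full AFL. It is not even the closure, under the full AFL operations and substitution, of the languages of a recursively enumerable set of context-free grammars.

## A Missing proofs

### Proof of Lemma 3.2

The two-counter machines that do not halt when started with empty counters are not recursively enumerable [Min67]. Given such a machine, represent the counter values $x,y$ by a cell with $2^x3^y$ letters $a$.

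Introduce three instructions for each transition, one of each colour. The pair $(p,q)$ is $(2,1)$ or $(3,1)$ for an increment, $(1,2)$ or $(1,3)$ for a decrement, and $(1,1)$ for a successful zero test. Let $R$ consist of the rounds in which:

- the first cell contains one $a$;
- the instructions form a path from the initial state to the halting state;
- the number of $a$'s in the cell before a zero test is not divisible by $2$ (first counter) or by $3$ (second counter).

This set is regular, and its rounds with only exact steps are the halting computations. ∎

### Proof of Lemma 3.4

(1) The language $\{\#\rho c^{|\rho|+1}\mid\rho\in R\}$ is linear. This gives both claims about $H$.

The faulty cores with instruction $\gamma$ form a linear language. So does
$$\{b^i\alpha b^j\,\beta\, b^k\alpha b^l\mid i,j,k,l\ge1,\ i+j=k+l\},$$
with new letters $\alpha,\beta$. Substitute the faulty cores with instruction $\gamma$ for $\alpha$. For $\beta$, substitute the words that contain $r$ and begin and end with a mark. Add an arbitrary mark at each end, and take the union over $\gamma$. The resulting language $C$ is nonexpansive by (F3).

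With $\Sigma$ the whole alphabet,
$$Z=F\cap\Sigma^*C\,(\Sigma^*r\Sigma^*C)^4\,\Sigma^* ,$$
which is nonexpansive as well.

(2) Each deletion leaves a gap in $z'$ that lies inside, or at the border of, at most two windows. All other steps of $z'$ are steps of $z$ with unchanged windows. So every collision of $z'$ involves one of at most four steps, and $z'$ cannot have five disjoint collisions. ∎

### Proof of Lemma 4.1

*Brackets.* Read $\#$ and every letter of a round as an opening bracket $g$, closed by $c$. The other pairs are $\ell,\bar\ell$ and $r,\bar r$. Let $\operatorname{red}(x)$ be the result of cancelling the factors $gc$, $\ell\bar\ell$, $r\bar r$ in $x$ as long as possible. Let $\varphi(x)$ be the value of $x$ in the free group on $g,\ell,r$, with closing brackets read as inverses.

A word with empty reduct is the depth-first tour of an ordered tree with labelled edges. Suppose the word is also in $F$. Then $\bar\ell$ is always followed by $r$, and $r$ is always preceded by $\bar\ell$. Moreover, $c$ and $\bar r$ are never followed by an opening bracket. So every branching node has exactly an $\ell$-edge and an $r$-edge, and every branch ends in a chain labelled $\#\rho$ with $\rho\in R$. Thus
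$$H=\{z\in F\mid \operatorname{red}(z)\text{ is empty}\}.$$

For a factor $x$ of a word of $H$, the word $\operatorname{red}(x)$ spells the path between the two tree nodes at which $x$ starts and ends. It consists of closing brackets followed by opening brackets. If both kinds occur, they meet in $\bar\ell r$. So it is also reduced in the free group, and $|\operatorname{red}(x)|=|\varphi(x)|$.

*Construction.* Compute a grammar $G_0$ for $L(G)\cap F$, say with $m$ variables. Call a derivation tree of $G_0$ *tame* if its yield has empty reduct and the yield of every node has a reduct of length at most $2^m$.

Annotate each variable with the reduct of its yield, or with an overflow symbol once the bound has been exceeded in its subtree. This gives unfoldings for the language $L_{\rm t}$ of yields of tame trees and the language $L_{\rm o}$ of yields of the other trees. We have $L_{\rm t}\subseteq H$.

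Next, $H\setminus L_{\rm t}$ is effectively context-free. The trees whose tours are in $H$ form an MSO-definable set. A gap of the tour is a visit to a node, and each node is visited at most three times. Consider the statements

> $X$ derives the factor from the $i$-th visit of the node $x$ to the $j$-th visit of the node reached from $x$ by the path $\pi$, and all reducts in this derivation have length at most $2^m$.

Here $|\pi|\le2^m$, so these are finitely many monadic predicates of $x$. They are the least predicates closed under local rules read off from the productions of $G_0$. Hence they are MSO-definable, and so is membership of the tour in $L_{\rm t}$. Now apply (F1) to the complement.

Let $K$ generate $L_{\rm o}\cup(H\setminus L_{\rm t})$.

(1) Let $z\in F\setminus L(K)$. If $z\in L(G)$, then $z\in L_{\rm t}\subseteq H$. If $z\in H$, then $z\in L_{\rm t}\subseteq L(G)$.

(2) Assume $L(G)=L_P$, and suppose that $z\in L(K)$ has no collision. Then $z\in L_P\setminus Z$, so $z\in H$ and $z\in L(G_0)$. We show that every derivation tree of $z$ in $G_0$ is tame. This gives $z\notin L_{\rm o}$ and $z\in L_{\rm t}$, a contradiction.

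Let the context from $u$ to $v$ be a pump tree. Removing it gives a word $z'\in L_P$. By Lemma 3.4(2), $z'\notin Z$, so $z'\in H$. Hence $\varphi(z')=\varphi(z)=1$, and the yields of $u$ and $v$ have the same value under $\varphi$.

It follows by induction that a subtree containing $k$ distinct variables has a value of length at most $2^{k-1}$. Indeed, its value equals that of a lowest node in it carrying the root variable. That node either derives a single letter or has two children whose subtrees contain fewer than $k$ variables. Since $|\operatorname{red}|=|\varphi|$ on factors of $z$, the tree is tame. ∎

### Proof of Lemma 4.3

(1) The sentential forms derivable from $X$ form a context-free language, and the conditions on the exponents in a patch are linear. So by (F2) we can compute the finite set of triples that have a patch. Given this set, patchability is an MSO property of derivation trees, and (F1) applies.

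(2) Let $u,v$ link $(s,s')$, with tags $T_1,\dots,T_4$ as in Definition 4.2.

First, no step has two partners. Suppose a step has two partners on the same side. Then the outer linking node for the nearer partner crosses the inner linking node for the farther one. If the partners are on opposite sides, the two outer linking nodes cross.

Now let $t$ be a neighbour of $s$ or $s'$ that is linked with some $t'$. The left or the right tag of $t$ is an inner tag of $s$ or $s'$, so one of the nodes linking $t$ and $t'$ has an end in that inner tag. This node crosses neither $u$ nor $v$, so its other end also lies in the window of $s$ or of $s'$. Hence $t'$ is $s$, $s'$ or a neighbour of one of them.

The steps $t,t'$ have the same colour, which differs from that of $s$ and $s'$. So they are either the two predecessors or the two successors of $s$ and $s'$. In the first case, their outer linking node starts to the left of $T_1$ and ends in an inner tag of $s'$, so it crosses $u$. The second case is symmetric. ∎

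### Proof of Lemma 5.1

*Skeletons.* The *skeleton* of a derivation tree is the binary tree whose leaves are the nodes deriving a single mark, and whose inner nodes are the nodes both of whose children have marks in their yields.

An *edge* of the skeleton stands for a path in the derivation tree, together with the subtrees hanging off this path. These subtrees yield only $b$'s. The edge thus *contributes* some $b$'s on its left and some on its right.

**Claim.** If an edge contributes more than $N$ letters to a tag, then a socket within that edge feeds the tag.

If a hanging subtree on that side has more than $2^n$ leaves, it contains a pump tree, which gives the socket. Otherwise more than $n$ subtrees hang on that side. Two of their parents then carry the same variable, and the context between them gives the socket.

(1) Treat the variable $Y$ of the patch as a further mark. The skeleton of the patch then has $2\mu$ edges. An inner tag has more than $3N\mu$ letters, so the Claim applies to one of them.

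(2) Fix a derivation tree of a word $z$ whose tags all have length at least $\Lambda(K)$.

*Spines.* A *right spine* is a maximal chain of skeleton edges leading to right children. Its right contributions all go to the same tag, if there are any. *Left spines* are defined symmetrically.

Every tag sits at an inner skeleton node $x$, between the marks of its two subtrees. It is made up of contributions from:

- the two edges leaving $x$;
- the right spine starting at the left child of $x$;
- the left spine starting at the right child of $x$.

Call a spine *rich* if more than $3n$ of its edges contribute to its tag. If neither spine of a tag is rich, then at most $6n+2$ edges contribute to the tag. One of them contributes more than $N$ letters. So every tag has a rich spine, or is fed by a socket within one of its edges.

*Choice of pump trees.* Give each right child $v$ in the skeleton one of three *statuses*, determined by the left spine starting at $v$:

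- *empty*, if this spine contributes nothing to the left;
- *good*, if it is rich or contains a socket feeding its tag;
- *other*, in the remaining case.

On each rich right spine, consider the lower endpoints of the contributing edges. Two of them, $v$ above $v'$, have the same variable and the same status. Choose the pump tree from $v$ to $v'$. Proceed symmetrically on rich left spines.

Consider a pump tree chosen on a right spine. On its right side it yields only $b$'s, at least one, and these belong to the tag of the spine. On its left side it yields at least one mark.

The skeleton nodes on the path from $v$ to $v'$ are all right children, whereas those of a pump tree chosen on a left spine are all left children. So the paths of different chosen pump trees are disjoint. Consequently, two chosen pump trees are either disjoint, or one lies in a subtree hanging off the path of the other.

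*Iteration.* We repeat the chosen pump trees one at a time. At each stage we take one that is not contained in another still waiting to be repeated. Its copies inherit the chosen pump trees inside it, and these copies join the waiting ones.

Each stage replaces a waiting pump tree by finitely many strictly smaller ones, so the process terminates. A pump tree that has been repeated is never copied afterwards.

We maintain the following invariant: every tag is fed by a socket within one of its edges, or has a chosen pump tree, waiting or repeated, on one of its spines.

Consider repeating the pump tree from $v$ to $v'$ on a right spine; left spines are symmetric. Among the existing tags, this lengthens the tag of that spine and no other. The new tags inside a copy are copies of old tags, together with their sockets and chosen pump trees.

It remains to consider the junction of two consecutive copies. It looks like the old junction at the skeleton parent of $v'$, except that the left spine of $v'$ is replaced by that of $v$. These two nodes have the same status. If the old junction contains no $b$, neither does the new one. Otherwise the new tag again has a feeding socket or a chosen pump tree. So the invariant is preserved.

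*Lengths.* Set $D=2|z|$. In the final tree, each tag has a base length of at most $D$, and it is lengthened by at most two stages of the process. A stage that adds $k$ copies adds between $k$ and $k|z|$ letters, and it does so to exactly one tag.

Call a tag long if some stage lengthened it, and short otherwise. Short tags are fed, by the invariant. At each stage, choose $k$ greater than $\Theta$ and greater than three times the sum of $D$ and all the lengthenings made so far. Then every long tag exceeds $\Theta$. Of two long tags, the one lengthened last is more than three times as long as the other. ∎
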